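\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\def\mbf{\mathbf}
\def\mc{\mathcal}
\def\expe{\mathbb{E}}
\def\prob{\mathbb{P}}
\def\cdep{C_{\mathrm{dep}}}

\title{List size and common randomness near capacity for AVC models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the jammer of an arbitrarily varying channel (AVC) sees the codeword, the randomized coding capacity can be approached by combining a list-decodable code with a short secret key. At rate $\epsilon$ below capacity, random codes have lists of size about $1/\epsilon$. The lower bound for general codes, which follows from Blinovsky's 1986 work on bit flips, has order $\log(1/\epsilon)$. This paper proves that every code needs lists of size $\Omega(\log^2(1/\epsilon))$. Equivalently, the rate lost by using lists of size $L$ is at least $\exp(-O(\sqrt{L}))$, so it does not decay exponentially in $L$. The result holds for Hamming errors over every alphabet, and more generally for every state-deterministic AVC in which each output can be reached from each input. The number of keys needed per unit of blocklength is shown to be polynomially equivalent to the optimal list size, which gives a converse for common randomness that grows without bound as the rate approaches capacity. Finally, for bit flips the order $\log^2(1/\epsilon)$ is shown to be the largest possible for lists that can be assembled one codeword at a time.
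\end{abstract}

\section{Introduction}

Interference that depends on the transmitted signal is hard to describe statistically. A conservative model gives control of the channel to a jammer who reads the whole codeword and then corrupts it, subject to a cost constraint. Sarwate and Gastpar \cite{SG} call this an AVC with \emph{nosy noise}. Extending work of Langberg \cite{Langberg}, they found its randomized coding capacity $\cdep(\Lambda)$, and they built both block codes and rateless codes for it. Their decoders first narrow the message down to a list and then use a shared key to select one entry. At a gap $\epsilon$ from capacity the list has $O(1/\epsilon)$ entries, and the error bound for a given key size is proportional to this number. They left lower bounds on the common randomness as an open problem.

This leads to two questions: how long must the list be, and how many keys are needed, as $\epsilon\to0$? The first is a well-known problem in coding theory even for bit flips, where the known upper and lower bounds are $O(1/\epsilon)$ and $\Omega(\log(1/\epsilon))$ \cite{GN}. We show that the second question is the same problem up to a polynomial.

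Our main result raises the lower bound to $\Omega(\log^2(1/\epsilon))$. To our knowledge this is the first improvement in its order of growth since Blinovsky's work \cite{Blinovsky86}. We obtain it for a general class of AVCs. The proof starts from a received word that is slightly too far from exponentially many codewords, and edits that word in about $\log(1/\epsilon)$ rounds. Each round brings about $\log(1/\epsilon)$ new codewords within the jammer's reach. The edits shrink geometrically, so later rounds cannot undo earlier ones. We do not close the gap to $O(1/\epsilon)$, and we prove a result that explains why this kind of argument stops at $\log^2(1/\epsilon)$.

\subsection*{Related work and context}

The bound $O(1/\epsilon)$ for Hamming errors comes from random coding \cite{ZP,Elias}. List codes for AVCs go back to Ahlswede \cite{Ahlswede}, and the version with cost constraints is stated in \cite{SG}. For random codes and random linear codes, list size of order $1/\epsilon$ is also necessary \cite{GN,GLMRSW}. These results say nothing about the best code. The monograph \cite{DJLSZ} surveys the wider area.

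Blinovsky bounded the rate of every code with list size $L$ \cite{Blinovsky86,Blinovsky05}; see \cite{RYZ} for a complete treatment of larger alphabets and list recovery. His bound approaches capacity exponentially fast in $L$. Stronger bounds are known for particular list sizes and rates \cite{ABL,Polyanskiy}, including recent progress for $L=1$ \cite{AG}. Guruswami and Vadhan \cite{GV} determined the order of the list size when the error fraction approaches its maximum, which is a different limit from ours.

The closest work is that of Guruswami and Narayanan \cite{GN}. They gave a short proof of the logarithmic bound, and showed that it cannot be improved by using only zero-rate bounds for constant-weight codes. For the stronger requirement of \emph{average-radius} list decoding they proved a bound of $\Omega(\epsilon^{-1/2})$. That proof moves the center of a ball toward one special codeword, at only a second-order loss to the others. We borrow this idea. In their setting one codeword's gain can be shared through the average. Here every codeword must gain, and we achieve this with groups of special codewords at geometrically separated scales.

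For common randomness, Langberg \cite{Langberg} showed that $\Theta(\log n)$ bits are necessary and sufficient against bit flips. Bhattacharya, Budkuley and Jaggi \cite{BBJ} located the threshold at $\log n$ bits for state-deterministic AVCs on which a key increases the capacity. Our converse concerns the dependence on the gap to capacity.

Section \ref{sec:defs} gives the model and Section \ref{sec:main} states the results. Section \ref{sec:tools} collects three lemmas on subcodes. The converses for list size and for common randomness are proved in Sections \ref{sec:list} and \ref{sec:key}.

\section{Channel models and definitions}\label{sec:defs}

Let $W(y|x,s)$ be an AVC with finite alphabets $\mc X,\mc Y,\mc S$ and a state cost $l(s)\ge0$ with $\min_s l(s)=0$. The total cost of a state sequence of length $n$ may not exceed $n\Lambda$. We take the channel to be \emph{state-deterministic}, so that $W(y|x,s)\in\{0,1\}$. The price of turning $x$ into $y$ is
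\[
d(x,y)=\min\{l(s): W(y|x,s)=1\},\qquad d(\mbf x,\mbf y)=\sum_{i=1}^n d(x_i,y_i).
\]
We assume that every output can be reached from every input, so that $d^*=\max_{x,y}d(x,y)$ is finite. Every finite nonnegative matrix with a zero in each row arises in this way. Logarithms are natural, and $h_b$ is the binary entropy function.

\subsection{Information quantities}

For an input distribution $P$ let
\[
R(P,\Lambda)=\min\Big\{I(P,V):\sum_{x,y}P(x)V(y|x)d(x,y)\le\Lambda\Big\}.
\]
The randomized coding capacity under nosy noise is \cite{SG}
\[
C=\cdep(\Lambda)=\max_P R(P,\Lambda).
\]
Throughout we assume $\Lambda>0$ and $C>0$. A \emph{constant} is a positive number that depends only on $\mc X$, $\mc Y$, $d$ and $\Lambda$.

\subsection{List codes and randomized codes}

The \emph{ball} with center $\mbf y\in\mc Y^n$ is $\{\mbf x\in\mc X^n: d(\mbf x,\mbf y)\le n\Lambda\}$. The \emph{list size} of a code $\mc C\subseteq\mc X^n$ is the largest number of codewords in one ball. Let $L(\epsilon)$ be the least $L$ such that, for infinitely many $n$, some code with at least $e^{n(C-\epsilon)}$ words has list size at most $L$. Random coding gives $L(\epsilon)=O(1/\epsilon)$ \cite{SG}.

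An $(n,N,K)$ \emph{randomized code} consists of encoders $\phi_k:[N]\to\mc X^n$ and decoders $\psi_k:\mc Y^n\to[N]$, indexed by a key $k$ that is uniform on $[K]$. Its \emph{nosy error} is
\[
\max_{i\in[N]}\ \max_{J}\ \frac1K\,\big|\{k:\psi_k(J(\phi_k(i)))\ne i\}\big|,
\]
where $J$ ranges over the maps $\mc X^n\to\mc Y^n$ with $d(\mbf x,J(\mbf x))\le n\Lambda$ for all $\mbf x$. Let $K_n(\epsilon)$ be the least $K$ for which some code with $N\ge e^{n(C-\epsilon)}$ has nosy error at most $1/4$, and put
\[
\mc K(\epsilon)=\liminf_{n\to\infty}K_n(\epsilon)/n.
\]

\section{Main results and contributions}\label{sec:main}

\subsection{List size}

\begin{theorem}\label{thm:list}
There is a constant $A$ with the following property. For every $L\ge1$ and all sufficiently large $n$, every code $\mc C\subseteq\mc X^n$ with list size at most $L$ satisfies
\[
\frac1n\log|\mc C|\le \cdep(\Lambda)-e^{-A\sqrt L}.
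\]
In particular, $L(\epsilon)\ge A^{-2}\log^2(1/\epsilon)$ for $0<\epsilon<1$.
\end{theorem}

The proof is in Section \ref{sec:list}. No linearity or other structure is assumed of the code.

\begin{example}[Bit flips]
Let $\mc X=\mc Y=\{0,1\}$, let $d$ be the Hamming distance, and let $\Lambda=p\in(0,1/2)$. Then $C=\log2-h_b(p)$. The theorem says that every long binary code of rate $C-\epsilon$ has $\Omega_p(\log^2(1/\epsilon))$ codewords in some Hamming ball of radius $pn$.

The idea of the proof is easy to see here. Suppose that exponentially many codewords lie at distance slightly more than $pn$ from $\mbf y$. Flip $\mbf y$ on a small random set $\mc A$, and keep the codewords that disagreed with $\mbf y$ on a fraction $1-p$ of $\mc A$. Their distance falls by $(1-2p)|\mc A|$. The logarithm of their number falls by about $D(1-p\|p)|\mc A|=(1-2p)h_b'(p)|\mc A|$. This is the rate at which the volume of a ball shrinks with its radius, so to first order the move costs nothing.

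Now mark $T$ of the codewords in advance, and draw $\mc A$ from the roughly $p^Tn$ positions where all of them disagree with $\mbf y$. The marked words gain $|\mc A|$ in place of $(1-2p)|\mc A|$. They keep part of this advantage if all later moves together are a small constant factor smaller than $|\mc A|$. We can therefore mark $T$ new words at each of $T$ scales, provided that $\epsilon$ and the second-order losses are below the smallest scale. This is possible with $\epsilon=e^{-O(T)}$.
\end{example}

\begin{example}[Larger alphabets]
The theorem applies to $q$-ary Hamming errors for $0<\Lambda<1-1/q$, and to the Lee metric and every other metric on a finite alphabet. It also applies to list recovery with a positive fraction of errors, where $\mc Y$ consists of the $\ell$-element subsets of $\mc X$ and $d(x,y)=\mbf 1(x\notin y)$. In each case we need only $\Lambda>0$ and $C>0$.
\end{example}

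\subsection{Common randomness}

\begin{theorem}\label{thm:key}
There are constants $a_1$ and $A_1$ such that, for all sufficiently small $\epsilon>0$,
\[
a_1\,\frac{L(2\epsilon)}{\log(eL(2\epsilon))}\le\mc K(\epsilon)\le A_1\,L(\epsilon/2)^2 .
\]
In particular, $\mc K(\epsilon)=\Omega\big(\log^2(1/\epsilon)/\log\log(1/\epsilon)\big)$.
\end{theorem}

The upper bound is the usual authentication construction \cite{WC,Langberg}. The lower bound shows that it cannot be bypassed: every randomized code with few keys contains a list code of almost the same rate with short lists. Thus no fixed multiple of $n$ keys suffices for all rates below capacity, even at error probability $1/4$.

\subsection{Lists built one codeword at a time}

Consider a uniformly random binary code of rate $\log2-h_b(p)-\epsilon$, and fix words $\mbf x_1,\dots,\mbf x_{j-1}$. The expected number of other codewords that extend them to the joint type of $(X_1,\dots,X_j)$ is
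\[
\exp\big(n\,[H(X_j|X_1,\dots,X_{j-1})-h_b(p)-\epsilon]+o(n)\big).
\]
It is natural to call a joint type \emph{sequential} if none of these exponents is negative. The next result says that a search confined to sequential types cannot improve the order in Theorem \ref{thm:list}.

\begin{theorem}\label{thm:barrier}
Let $0<p<1/2$ and $0<\epsilon<1/2$. Suppose that binary random variables $Y,X_1,\dots,X_L$ satisfy
\[
\prob(X_j\ne Y)\le p,\qquad H(X_j|X_1,\dots,X_{j-1})\ge h_b(p)+\epsilon\qquad(1\le j\le L).
\]
Then $L=O_p(\log^2(1/\epsilon))$.
\end{theorem}

This is a statement about joint types. It is not an upper bound on $L(\epsilon)$.

\section{Three tools for selecting subcodes}\label{sec:tools}

The lemmas in this section are proved in the Appendix. All $o(n)$ terms refer to $n\to\infty$ with the other parameters fixed, and they are uniform in the code. Define the constants
\[
\beta_-=\frac{C}{2d^*},\qquad \beta_+=\frac{\log|\mc X|}{\Lambda},\qquad \omega=e^{\beta_+d^*},\qquad u=\frac{C}{8\omega|\mc Y|}.
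\]
Note that $\omega>1$ and $u<1$.

\subsection{Choosing a first center}

The first lemma finds a center together with an edit $a\to b$ that is neutral to first order.

\begin{lemma}\label{lem:start}
Let $0<\eta\le\min\{\Lambda/2,\,C\Lambda/(24\log|\mc X|)\}$ and $0<\epsilon\le C/4$. Let $n$ be large and $|\mc C|\ge e^{n(C-\epsilon)}$. Then either some ball contains $e^{nC/24}$ codewords, or there are $\beta\in[\beta_-,\beta_+]$, distinct $a,b\in\mc Y$, a word $\mbf y\in\mc Y^n$ and a set $\mc P\subseteq\mc C$ with
\[
\log|\mc P|\ge n(\beta\eta-\epsilon)-o(n)
\]
and the following properties. Put
\begin{equation}\label{eq:r}
r(x)=e^{\beta(d(x,a)-d(x,b))}\in[\omega^{-1},\omega].
\end{equation}
Every $\mbf x\in\mc P$ satisfies $d(\mbf x,\mbf y)\le n(\Lambda+\eta)+o(n)$ and
\begin{equation}\label{eq:neutral}
\sum_{i:\,y_i=a}(r(x_i)-1)=o(n),\qquad \sum_{i:\,y_i=a}|r(x_i)-1|\ge4un-o(n).
\end{equation}
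\end{lemma}

By \eqref{eq:r}, replacing $y_i=a$ by $b$ lowers $d(\mbf x,\mbf y)$ by $\beta^{-1}\log r(x_i)$.

\subsection{Regular sets of codewords}

For a nonempty $\mc P\subseteq\mc X^n$, let $\pi_i$ be the distribution of the $i$th letter of a uniformly chosen member. Call $\mc P$ \emph{regular} if, for every $\mc I\subseteq[n]$, at least half of its members satisfy
\[
\Big|\,|\{i\in\mc I:x_i=x\}|-\sum_{i\in\mc I}\pi_i(x)\Big|\le2|\mc X|^{1/2}n^{3/4}\qquad\text{for all }x\in\mc X.
\]
The next lemma is an energy increment argument of a standard kind, similar in purpose to correlation rounding \cite{RT}.

\begin{lemma}\label{lem:regular}
Every nonempty $\mc P\subseteq\mc X^n$ has a regular subset of size at least $e^{-\sqrt n}|\mc P|$.
\end{lemma}

\subsection{Moving the center}

With $\beta,a,b,r$ as in Lemma \ref{lem:start}, and for a regular set with marginals $\pi_i$, write
\[
g_i=\expe_{\pi_i}[r-1],\qquad f_i=\expe_{\pi_i}[r\log r],\qquad v_i=\expe_{\pi_i}|r-1|.
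\]
For $0<r\le\omega$ we have $r\log r-r+1\ge(r-1)^2/(2\omega)$. Hence
\begin{equation}\label{eq:fg}
g_i+\frac{v_i^2}{2\omega}\le f_i\le\omega^2,\qquad v_i\le\omega .
\end{equation}

\begin{lemma}\label{lem:move}
Let $\mc P$ be regular, $\mbf y\in\mc Y^n$, $\mc I\subseteq\{i:y_i=a\}$ and $0<\lambda\le1/(2\omega)$. Put $G=\sum_{i\in\mc I}g_i$ and $F=\sum_{i\in\mc I}f_i$. There are $\mc A\subseteq\mc I$ and a nonempty $\mc P'\subseteq\mc P$ such that, if $\mbf y'$ is obtained from $\mbf y$ by writing $b$ on $\mc A$, then
\begin{align}
&|\mc A|\le\lambda\omega|\mc I|,\qquad |\mc A|=\lambda(|\mc I|+G)+o(n),\label{eq:m1}\\
&d(\mbf x,\mbf y')=d(\mbf x,\mbf y)-\lambda F/\beta+o(n)\quad\text{for all }\mbf x\in\mc P',\label{eq:m2}\\
&\log|\mc P'|\ge\log|\mc P|-\lambda F+\lambda G-2\omega^2\lambda^2|\mc I|-o(n).\label{eq:m3}
\end{align}
\end{lemma}

Thus the move exchanges log-size for cost at the rate $\beta$. Its net profit is $\lambda G$, up to a second-order loss.

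\section{A converse for list decoding}\label{sec:list}

Fix an integer $T\ge1$. We show that, for a suitable constant $B$ and large $n$, every code with at least $\exp(n(C-e^{-5BT}))$ words has $T^2$ words in one ball.

\subsection{The jamming strategy}

\noindent\textbf{Algorithm I: Building a list}
\begin{enumerate}
\item Use Lemma \ref{lem:start} to find a center $\mbf y^{(0)}$ and a pool of codewords $\mc P_0$.
\item For $j=0,\dots,T-1$, make the pool regular and do one of the following.
\begin{enumerate}
\item If the edit $a\to b$ is noticeably profitable on some positions, use it to bring exponentially many codewords into one ball, and stop.
\item Otherwise mark $T$ new words of the pool. Apply Lemma \ref{lem:move} on positions where all $T$ words carry the same favorable letter. This gives $\mbf y^{(j+1)}$ and $\mc P_{j+1}$.
\end{enumerate}
\item Output $\mbf y^{(T)}$ and the $T^2$ marked words.
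\end{enumerate}

\subsection{Choice of parameters}

Define the constants
\[
\theta=\frac{u}{8|\mc X|\omega^3},\quad \kappa=\frac{u}{8\omega^3},\quad \Gamma=\frac{4\omega^2\beta_+}{u^2},\quad \rho=\frac{\kappa}{4(1+\Gamma d^*)},\quad \Delta=2+\frac{15\Gamma\omega^2}{u\beta_-}.
\]
Let $\tau=e^{-BT}$. For $0\le j\le T$ and $\beta\in[\beta_-,\beta_+]$ put
\[
\eta_j=\rho^j\tau^4,\qquad \gamma_j=\Delta^j\tau^5,\qquad \sigma_j=\frac{5\omega^2\gamma_j}{\beta\eta_j},\qquad \alpha=\frac{u\,\theta^T}{2\omega|\mc X|}.
\]
Here $\eta_j$ is the excess cost of the pool after $j$ rounds, and $\gamma_j$ bounds the accumulated loss in its log-size.

We have $\tau\le\gamma_j/\eta_j\le(\Delta/\rho)^T\tau$ and $\eta_j\le\tau^4$, while $\alpha$ is at least a constant to the power $T$. So we can fix a constant $B$, independent of $T$, for which Lemma \ref{lem:start} applies with $\eta=\eta_0$ and $\epsilon=\gamma_0$, and for which the following hold for all $j\le T$:
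\begin{align}
&\gamma_j\le\beta\eta_j/2,\qquad 3\omega\sigma_j/u\le u^2/(4\omega),\label{eq:p1}\\
&8\omega^2\beta\eta_j\le\sigma_j^2,\qquad 2\omega\Gamma\eta_0\le\sigma_j,\label{eq:p2}\\
&2\Gamma^2\eta_0^2/\alpha\le\gamma_0,\qquad \Gamma\eta_0/\alpha\le1/2.\label{eq:p3}
\end{align}
Note that \eqref{eq:p1} implies $\sigma_j\le u$.

\subsection{Analysis of one round}

Let $\beta,a,b,\mbf y^{(0)},\mc P_0$ come from the second alternative of Lemma \ref{lem:start}. Call $(\mbf y^{(j)},\mc P_j)$ a \emph{stage-$j$ pair} if $\mc P_j\subseteq\mc P_0$, the word $\mbf y^{(j)}$ is obtained from $\mbf y^{(0)}$ by changing at most $\Gamma(\eta_0-\eta_j)n$ letters from $a$ to $b$, and
\begin{align}
d(\mbf x,\mbf y^{(j)})&\le n(\Lambda+\eta_j)+o(n)\quad\text{for all }\mbf x\in\mc P_j,\label{eq:inv1}\\
\log|\mc P_j|&\ge n(\beta\eta_j-\gamma_j)-o(n).\label{eq:inv2}
\end{align}
The initial pair is a stage-$0$ pair. By \eqref{eq:p1}, the pool of every such pair is exponentially large.

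\begin{lemma}[One round]\label{lem:round}
Let $j<T$ and $\delta_j=\eta_j-\eta_{j+1}$. Suppose we are given a stage-$j$ pair and at most $T^2$ words already marked. For large $n$, one of the following holds.
\begin{enumerate}
\item Some ball contains at least $\exp(n\gamma_j/2-o(n))$ codewords.
\item There are a stage-$(j+1)$ pair, whose center differs from $\mbf y^{(j)}$ in at most $\Gamma\delta_jn$ positions, and $T$ distinct unmarked codewords $\mbf x$, each satisfying
\begin{equation}\label{eq:bonus}
d(\mbf x,\mbf y^{(j+1)})\le n(\Lambda+\eta_{j+1}-\kappa\delta_j)+o(n).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\eta,\gamma,\sigma,\delta$ for $\eta_j,\gamma_j,\sigma_j,\delta_j$. By Lemma \ref{lem:regular} we may assume that $\mc P_j$ is regular. Let $\mc N=\{i:y^{(j)}_i=a\}$. This set is obtained from the index set in \eqref{eq:neutral} by deleting at most $\Gamma\eta_0n$ positions. Averaging \eqref{eq:neutral} over $\mc P_j$ and using $2\omega\Gamma\eta_0\le\sigma\le u$ gives
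\begin{equation}\label{eq:sums}
\sum_{i\in\mc N}g_i\ge-\sigma n,\qquad \sum_{i\in\mc N}v_i\ge3un .
\end{equation}
Let $g_i^+=\max\{g_i,0\}$.

\textbf{A profitable edit.} Suppose first that $\sum_{i\in\mc N}g_i^+>\sigma n$. Take $\mc I=\{i\in\mc N:g_i>0\}$. By \eqref{eq:fg}, $\sigma n<G\le F\le\omega^2n$. Choose $\lambda$ so that $\lambda F=(\beta\eta+\gamma)n$. By \eqref{eq:p1} and \eqref{eq:p2},
\[
\frac{\beta\eta}{\omega^2}\le\lambda\le\frac{2\beta\eta}{\sigma}\le\frac{\sigma}{4\omega^2},
\]
so Lemma \ref{lem:move} applies. Every word of $\mc P'$ has cost at most $n(\Lambda-\gamma/\beta)+o(n)\le n\Lambda$ from $\mbf y'$. Moreover,
\[
\frac1n\log|\mc P'|\ge-2\gamma+\lambda\sigma-2\omega^2\lambda^2-o(1)\ge-2\gamma+\frac{\beta\eta\sigma}{2\omega^2}-o(1)=\frac\gamma2-o(1).
\]
This is the first alternative. From now on assume $\sum_{i\in\mc N}g_i^+\le\sigma n$.

\textbf{Good positions.} By \eqref{eq:sums} we now have $\sum_{i\in\mc N}|g_i|\le3\sigma n$. So at most $un/\omega$ positions of $\mc N$ have $|g_i|>3\omega\sigma/u$. Since $v_i\le\omega$, \eqref{eq:sums} also shows that at least $2un/\omega$ positions have $v_i\ge u$. Hence at least $un/\omega$ positions of $\mc N$ are \emph{good}, meaning that
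\begin{equation}\label{eq:good}
v_i\ge u,\qquad |g_i|\le3\omega\sigma/u\le u^2/(4\omega).
\end{equation}
At a good position, \eqref{eq:fg} gives
\begin{equation}\label{eq:progress}
f_i\ge u^2/(4\omega).
\end{equation}
Also $\expe_{\pi_i}(r-1)^+=(v_i+g_i)/2$ and $\expe_{\pi_i}(1-r)^+=(v_i-g_i)/2$ are both at least $u/4$. In particular, some letter with $r>1$ has probability at least $u/(4\omega|\mc X|)\ge\theta$.

Let $\xi_i$ maximize $r$ among the letters of probability at least $\theta$, so that $r(\xi_i)>1$. We claim that
\begin{equation}\label{eq:advantage}
(1+g_i)\log r(\xi_i)-f_i=\expe_{\pi_i}\Big[r\log\frac{r(\xi_i)}{r}\Big]\ge\frac{u}{8\omega}.
\end{equation}
For a letter with $r<1$, the quantity in brackets is at least $r(1-r)\ge(1-r)/\omega$. These letters contribute at least $u/(4\omega)$ in total. Letters with $1\le r\le r(\xi_i)$ contribute a nonnegative amount. Each remaining letter has probability less than $\theta$, so together they contribute at least $-|\mc X|\theta\omega^2=-u/(8\omega)$. This proves \eqref{eq:advantage}.

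\textbf{Marking.} Some letter $\xi$ equals $\xi_i$ on a set $\mc I_0$ of at least $un/(\omega|\mc X|)$ good positions. Draw $T$ words independently and uniformly from $\mc P_j$. Let $\mc I$ be the set of positions in $\mc I_0$ at which all of them equal $\xi$. Then
\[
\expe|\mc I|=\sum_{i\in\mc I_0}\pi_i(\xi)^T\ge2\alpha n .
\]
The pool is exponentially large, so the words are distinct and unmarked with probability $1-o(1)$. Since $|\mc I|\le n$, we can fix $T$ distinct unmarked words for which $|\mc I|\ge\alpha n$.

\textbf{The move.} Choose $\lambda$ so that $\lambda F=\beta\delta n$. By \eqref{eq:fg} and \eqref{eq:progress},
\begin{equation}\label{eq:lambda}
\frac{\beta\delta n}{\omega^2}\le\lambda|\mc I|\le\frac{\Gamma\delta n}{\omega}.
\end{equation}
Thus $\lambda\le\Gamma\eta_0/(\omega\alpha)\le1/(2\omega)$ by \eqref{eq:p3}. Apply Lemma \ref{lem:move}, and put $\mbf y^{(j+1)}=\mbf y'$ and $\mc P_{j+1}=\mc P'$. By \eqref{eq:m1} at most $\Gamma\delta n$ letters change, and \eqref{eq:m2} gives \eqref{eq:inv1} for $j+1$.

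For the size of the pool, \eqref{eq:good}, \eqref{eq:lambda} and \eqref{eq:p3} give
\[
-\lambda G\le\frac{3\Gamma\delta\sigma}{u}\,n\le(\Delta-2)\gamma n,\qquad
2\omega^2\lambda^2|\mc I|\le\frac{2\Gamma^2\delta^2}{\alpha}\,n\le\gamma n .
\]
Substituting in \eqref{eq:m3} yields $\log|\mc P_{j+1}|\ge n(\beta\eta_{j+1}-\Delta\gamma)-o(n)$. This is \eqref{eq:inv2} for $j+1$.

Finally, each of the $T$ chosen words equals $\xi$ throughout $\mc A$. By \eqref{eq:m1}, \eqref{eq:advantage} and \eqref{eq:lambda}, its cost falls by
\[
\frac{|\mc A|\log r(\xi)}{\beta}\ge\frac{\lambda}{\beta}\Big(F+\frac{u|\mc I|}{8\omega}\Big)-o(n)\ge(1+\kappa)\delta n-o(n).
\]
These words belong to $\mc P_j$, so \eqref{eq:inv1} gives \eqref{eq:bonus}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:list}}

\begin{proof}
Given $L$, let $T=\lfloor\sqrt L\rfloor+1$. Then $T^2>L$ and $T\le2\sqrt L$. Let $n$ be large and suppose $|\mc C|\ge e^{n(C-\gamma_0)}$. Apply Lemma \ref{lem:start}, and then apply Lemma \ref{lem:round} for $j=0,\dots,T-1$. If the first alternative of either lemma ever occurs, some ball contains more than $L$ codewords.

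Otherwise we obtain $T^2$ distinct marked words. Let $\mbf x$ be one that was marked in round $j$. The later rounds change at most $\Gamma\sum_{i>j}\delta_in\le\Gamma\eta_{j+1}n$ letters of the center, and each change adds at most $d^*$ to the cost. By \eqref{eq:bonus}, the definition of $\rho$, and $\rho\le1/2$,
\[
\frac1n\,d(\mbf x,\mbf y^{(T)})\le\Lambda+(1+\Gamma d^*)\rho\,\eta_j-\kappa(1-\rho)\eta_j+o(1)\le\Lambda-\frac{\kappa\eta_j}{4}+o(1).
\]
So all the marked words lie in the ball with center $\mbf y^{(T)}$, and again the list size exceeds $L$. Since $\gamma_0=e^{-5BT}\ge e^{-10B\sqrt L}$, the theorem holds with $A=10B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:barrier}}

\begin{proof}
Let $Z_j=X_j\oplus Y$ and $U_j=H(Y|X_1,\dots,X_j)$. Expanding $H(X_j|X_1,\dots,X_{j-1})$ and using the hypothesis gives
\begin{equation}\label{eq:drop}
U_{j-1}-U_j\ge\epsilon+h_b(p)-H(Z_j|Y,X_1,\dots,X_{j-1}).
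\end{equation}
The right side is at least $\epsilon$, so $U_j\ge\epsilon$ for all $j<L$.

Let $\mu=-\log\big(2\sqrt{p(1-p)}\big)$, and let $m$ be the least odd integer with $\mu m\ge2\log(4e/\epsilon^2)$. Suppose $t+m<L$, and write $\mbf Z=(Z_{t+1},\dots,Z_{t+m})$. Sum \eqref{eq:drop} over this window. Since $\prob(Z_j=1)\le p<1/2$, we obtain
\[
U_t-U_{t+m}\ge m\,h_b(p)-H(\mbf Z)\ge D\big(P_{\mbf Z}\,\|\,\mathrm{Bernoulli}(p)^m\big).
\]
Let $w$ be the probability that a majority of the entries of $\mbf Z$ equal $1$. Under the product distribution this event has probability at most $e^{-\mu m}$. By data processing, the divergence is at least $w\mu m-h_b(w)$.

The majority of $X_{t+1},\dots,X_{t+m}$ estimates $Y$ with error probability $w$. Hence $\epsilon\le U_{t+m}\le h_b(w)\le2\sqrt w$. It follows that
\[
h_b(w)\le w\log(e/w)\le w\log(4e/\epsilon^2)\le w\mu m/2 .
\]
Therefore $U_t-U_{t+m}\ge h_b(w)\ge U_{t+m}$. So $U_j$ at least halves every $m$ steps, and $km<L$ implies $\epsilon\le U_{km}\le2^{-k}$. This gives $L\le m(1+\log_2(1/\epsilon))$.
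\end{proof}

\section{A converse for common randomness}\label{sec:key}

We now prove Theorem \ref{thm:key}. In the lower bound, the step that groups codewords by their sets of keys follows the pigeonhole argument of \cite{Langberg,BBJ}. The step that extracts a list code supplies the dependence on $\epsilon$.

\subsection{Proof of the lower bound}

\begin{proof}
Let $c_0=e^{-A}$, with $A$ from Theorem \ref{thm:list}, and let $\epsilon\le c_0/8$. Take an $(n,N,K)$ code with $n$ large, $N\ge e^{n(C-\epsilon)}$ and nosy error at most $1/4$. We may assume $K\le n^2$, since otherwise there is nothing to prove.

For a message $i$ and a word $\mbf x$ let $S(i,\mbf x)=\{k:\phi_k(i)=\mbf x\}$. Call $(i,\mbf x)$ \emph{safe} if this set is nonempty and, for every $\mbf y$ with $d(\mbf x,\mbf y)\le n\Lambda$, more than half of its keys satisfy $\psi_k(\mbf y)=i$. On an unsafe pair the jammer can cause an error with conditional probability at least $1/2$. The error bound therefore implies that every message belongs to at least one safe pair.

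A word $\mbf x$ belongs to at most $K$ safe pairs. Indeed, fix $\mbf y$ with $d(\mbf x,\mbf y)=0$; the message of each such pair equals $\psi_k(\mbf y)$ for some $k$. There are also only $K$ possible sizes for a key set. Hence there are an integer $m$ and a set $\mc U$ of at least $N/K^2\ge e^{n(C-2\epsilon)}$ words, each assigned one safe pair whose key set has size $m$.

Fix a center $\mbf y$. Each word of $\mc U$ in its ball has more than $m/2$ keys in its key set under which $\mbf y$ is decoded correctly. These groups of keys are disjoint, because a key $k$ in the group of $\mbf x$ satisfies $\mbf x=\phi_k(\psi_k(\mbf y))$. This has two consequences.

First, the list size of $\mc U$ is less than $2K/m$. By the definition of $L(2\epsilon)$, for large $n$ we get
\begin{equation}\label{eq:ratio}
K/m>L(2\epsilon)/2 .
\end{equation}

Second, words of $\mc U$ with the same key set form a code of list size $1$. By Theorem \ref{thm:list} there are at most $e^{n(C-c_0)}$ of them. Counting key sets gives $\binom Km\ge e^{n(c_0-2\epsilon)}$, and hence $m\log(eK/m)\ge nc_0/2$. Writing $t=K/m\ge1$, we have
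\[
\frac Kn\ge\frac{c_0}{2}\cdot\frac{t}{\log(et)} .
\]
The function $t/\log(et)$ is nondecreasing for $t\ge1$. So \eqref{eq:ratio} proves the lower bound with $a_1=c_0/4$. The last assertion of the theorem then follows from Theorem \ref{thm:list}.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}
Put $L=L(\epsilon/2)$, $t=8L$, $N=\lceil e^{n(C-\epsilon)}\rceil$ and $m=\lceil3t\log(N^2t)\rceil+1$. For infinitely many $n$ there is a code of list size at most $L$ whose words can be labeled by $[N]\times\mathbb Z_t$.

Choose $h:[N]\times[m]\to\mathbb Z_t$ uniformly at random. For $i\ne i'$ and $z\in\mathbb Z_t$, the equation $h(i',k_1)-h(i,k_1)=z$ has more than $2m/t$ solutions $k_1$ with probability at most $e^{-m/(3t)}<1/(N^2t)$. By a union bound we can fix $h$ so that this never happens.

The key is $(k_1,k_2)\in[m]\times\mathbb Z_t$. Message $i$ is sent as the word labeled $(i,h(i,k_1)+k_2)$. The decoder searches the ball around the output for a unique label consistent with the key. Given the message and the codeword, $k_1$ is uniform and the output is fixed. Each wrong label in the ball is therefore consistent with probability at most $2/t$. The nosy error is at most $2L/t=1/4$, and $K=mt=O(nL^2)$.
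\end{proof}

\section{Discussion}

We showed that lists of size $L$ lose at least $\exp(-O(\sqrt L))$ in rate against a jammer who sees the codeword. We also showed that the optimal list size governs the number of keys, up to a polynomial. The order of $L(\epsilon)$ remains open between $\log^2(1/\epsilon)$ and $1/\epsilon$. By Theorem \ref{thm:barrier}, a larger lower bound for bit flips must find lists whose joint type is not sequential in any order. Conversely, a family of codes in which every list has a sequential type in some order would show that Theorem \ref{thm:list} is tight.

Finiteness of $d$ is essential to our argument, because it limits the damage that a later edit does to a word marked earlier. Erasure channels and the real adder channel of \cite{SG} are therefore not covered. It would also be interesting to have a corresponding converse for the rateless codes of \cite{SG}, where the decoder has partial information about the state.

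\appendices
\section{Proofs of the lemmas}

\subsection{Proof of Lemma \ref{lem:start}}

\begin{proof}
Pass to a subcode of constant composition $P$, losing a polynomial factor. For any channel $V$, round $P\times V$ to a joint type with first marginal $P$, and choose $\mbf y$ uniformly from the type class of its second marginal. Each codeword has this joint type with $\mbf y$ with probability $e^{-nI(P,V)-o(n)}$ \cite{CK}. So for some $\mbf y$, the number of codewords with this joint type is at least
\begin{equation}\label{eq:count}
\exp\big(n(C-\epsilon-I(P,V))-o(n)\big).
\end{equation}

The function $R(P,\cdot)$ is convex and nonincreasing on $[0,\infty)$. It is at most $\log|\mc X|$ and it vanishes at $d^*$. Its slope on $[\Lambda/2,\infty)$ is therefore at most $2\log|\mc X|/\Lambda$ in absolute value. If $R(P,\Lambda+\eta)<C/2$, then $R(P,\Lambda-\eta)\le2C/3$. In that case \eqref{eq:count}, applied to a channel attaining $R(P,\Lambda-\eta)$, gives the first alternative.

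Now assume $R_0=R(P,\Lambda+\eta)\ge C/2$. Let $V$ attain $R_0$, with output distribution $Q$. Let $-\beta$ be a subgradient of $R(P,\cdot)$ at $\Lambda+\eta$, so that
\begin{equation}\label{eq:subgrad}
R(P,\Lambda')\ge R_0-\beta(\Lambda'-\Lambda-\eta)\qquad\text{for all }\Lambda'\ge0.
\end{equation}
Taking $\Lambda'=d^*$ and $\Lambda'=0$ shows that $\beta\in[\beta_-,\beta_+]$. Taking $\Lambda'=\Lambda$ gives $C-R_0\ge\beta\eta$. Thus \eqref{eq:count} provides $\mbf y$ and $\mc P$ with the required size and cost.

By \eqref{eq:subgrad}, $V$ minimizes $I(P,V')+\beta\,\expe_{P\times V'}[d]$ over all channels $V'$. Since $I(P,V')\le D(V'\|Q|P)$, with equality at $V'=V$, it also minimizes $D(V'\|Q|P)+\beta\,\expe_{P\times V'}[d]$. Hence $V(y|x)=Q(y)e^{-\beta d(x,y)}/Z(x)$ whenever $P(x)>0$, where $Z(x)$ is a normalizing factor. For $Q(y)>0$, the conditional distribution of the input given the output $y$ is
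\[
\Phi_y(x)=P(x)e^{-\beta d(x,y)}/Z(x).
\]
Choose $a$ with $Q(a)\ge1/|\mc Y|$. Since $\sum_yQ(y)D(\Phi_y\|\Phi_a)\ge I(P,V)\ge C/2$, there is $b\ne a$ with $Q(b)>0$ and $D(\Phi_b\|\Phi_a)\ge C/2$. We have $\Phi_b=r\,\Phi_a$, so $\expe_{\Phi_a}[r]=1$ and
\[
\frac C2\le\expe_{\Phi_a}[r\log r-r+1]\le\expe_{\Phi_a}(r-1)^2\le\omega\,\expe_{\Phi_a}|r-1| .
\]
Every $\mbf x\in\mc P$ has $nQ(a)\Phi_a(x)+O(1)$ occurrences of the letter $x$ among the positions where $y_i=a$. This gives \eqref{eq:neutral}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:regular}}

\begin{proof}
For a nonempty $S\subseteq\mc P$, let $\mbf m(S)\in\mathbb R^{n|\mc X|}$ be the vector of its marginal probabilities. Then $0\le\|\mbf m(S)\|^2\le n$. Choose $S$ to maximize $\|\mbf m(S)\|^2+\sqrt n\log|S|$. Comparison with $\mc P$ shows that $|S|\ge e^{-\sqrt n}|\mc P|$.

Split $S$ into nonempty parts $S_1,S_2$ of relative sizes $t_1,t_2$. By maximality, $\|\mbf m(S_k)\|^2\le\|\mbf m(S)\|^2+\sqrt n\log(1/t_k)$. Since $\mbf m(S)=t_1\mbf m(S_1)+t_2\mbf m(S_2)$,
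\[
t_1\|\mbf m(S_1)-\mbf m(S)\|^2\le\sum_{k=1}^2t_k\|\mbf m(S_k)\|^2-\|\mbf m(S)\|^2\le\sqrt n\,h_b(t_1)\le\sqrt n .
\]
Fix $\mc I$ and $x$, and put $z=2|\mc X|^{1/2}n^{3/4}$. Let $S_1$ consist of the members whose number of occurrences of $x$ in $\mc I$ exceeds its mean by more than $z$. If $S_1$ is nonempty, then it is a proper subset, and $\|\mbf m(S_1)-\mbf m(S)\|>z/\sqrt n$ by the Cauchy--Schwarz inequality. Hence $t_1\le n^{3/2}/z^2=1/(4|\mc X|)$. The same bound holds for deviations below the mean. A union bound over the letters and the two signs completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:move}}

\begin{proof}
By regularity and the pigeonhole principle, a fraction at least $\frac12(n+1)^{-|\mc X|}$ of $\mc P$ shares one composition $(n_x)_{x\in\mc X}$ on $\mc I$, with $n_x=\sum_{i\in\mc I}\pi_i(x)+o(n)$. Put each position of $\mc I$ into $\mc A$ independently with probability $\lambda$. Let $\mc P'$ consist of the words with this composition that have exactly $\lfloor\lambda r(x)n_x\rfloor$ occurrences of each letter $x$ in $\mc A$. Whenever $\mc P'$ is nonempty, \eqref{eq:m1} and \eqref{eq:m2} follow by summing over $x$.

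A binomial random variable with parameters $m$ and $\lambda$ equals $k$ with probability at least $(m+1)^{-1}e^{-mD(k/m\|\lambda)}$ \cite{CK}. For $0\le r\le\omega$, the inequality $\log z\le z-1$ gives
\[
D(\lambda r\|\lambda)\le\lambda(r\log r-r+1)+\frac{\lambda^2(1-r)^2}{1-\lambda}\le\lambda(r\log r-r+1)+2\omega^2\lambda^2 .
\]
Rounding changes $\lambda n_x(r\log r-r+1)$ by $o(n)$, because this function of $r$ is uniformly continuous on $[0,\omega]$. So each word with the chosen composition belongs to $\mc P'$ with probability at least
\[
\exp\big(-\lambda(F-G)-2\omega^2\lambda^2|\mc I|-o(n)\big).
\]
Choosing $\mc A$ to maximize $|\mc P'|$ makes $\mc P'$ nonempty and gives \eqref{eq:m3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{SG} A.~D. Sarwate and M.~Gastpar, ``Rateless codes for AVC models,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~7, 2010.

\bibitem{Langberg} M.~Langberg, ``Private codes or succinct random codes that are (almost) perfect,'' in \emph{Proc. IEEE Symp. Foundations of Computer Science}, 2004.

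\bibitem{GN} V.~Guruswami and S.~Narayanan, ``Combinatorial limitations of average-radius list-decoding,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~10, 2014.

\bibitem{Blinovsky86} V.~M. Blinovsky, ``Bounds for codes in the case of list decoding of finite volume,'' \emph{Probl. Inf. Transm.}, vol.~22, no.~1, 1986.

\bibitem{ZP} V.~V. Zyablov and M.~S. Pinsker, ``List concatenated decoding,'' \emph{Probl. Peredachi Inf.}, vol.~17, no.~4, 1981.

\bibitem{Elias} P.~Elias, ``Error-correcting codes for list decoding,'' \emph{IEEE Trans. Inf. Theory}, vol.~37, no.~1, 1991.

\bibitem{Ahlswede} R.~Ahlswede, ``Channel capacities for list codes,'' \emph{J. Appl. Probab.}, vol.~10, no.~4, 1973.

\bibitem{GLMRSW} V.~Guruswami, R.~Li, J.~Mosheiff, N.~Resch, S.~Silas, and M.~Wootters, ``Bounds for list-decoding and list-recovery of random linear codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, no.~2, 2022.

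\bibitem{DJLSZ} B.~K. Dey, S.~Jaggi, M.~Langberg, A.~D. Sarwate, and Y.~Zhang, ``Codes for adversaries: Between worst-case and average-case jamming,'' \emph{Found. Trends Commun. Inf. Theory}, vol.~21, no.~3--4, pp.~300--588, 2024.

\bibitem{Blinovsky05} V.~M. Blinovsky, ``Code bounds for multiple packings over a nonbinary finite alphabet,'' \emph{Probl. Inf. Transm.}, vol.~41, no.~1, 2005.

\bibitem{RYZ} N.~Resch, C.~Yuan, and Y.~Zhang, ``Zero-rate thresholds and new capacity bounds for list-decoding and list-recovery,'' in \emph{Proc. ICALP}, 2023.

\bibitem{ABL} A.~Ashikhmin, A.~Barg, and S.~Litsyn, ``A new upper bound on codes decodable into size-2 lists,'' in \emph{Numbers, Information and Complexity}. Kluwer, 2000.

\bibitem{Polyanskiy} Y.~Polyanskiy, ``Upper bound on list-decoding radius of binary codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~3, 2016.

\bibitem{AG} O.~Alrabiah and V.~Guruswami, ``Binary code rate bounds via classical--quantum channels,'' arXiv:2608.09347, 2026.

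\bibitem{GV} V.~Guruswami and S.~Vadhan, ``A lower bound on list size for list decoding,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~11, 2010.

\bibitem{BBJ} S.~Bhattacharya, A.~J. Budkuley, and S.~Jaggi, ``Shared randomness in arbitrarily varying channels,'' in \emph{Proc. IEEE Int. Symp. Information Theory}, 2019.

\bibitem{WC} M.~N. Wegman and J.~L. Carter, ``New hash functions and their use in authentication and set equality,'' \emph{J. Comput. Syst. Sci.}, vol.~22, no.~3, 1981.

\bibitem{RT} P.~Raghavendra and N.~Tan, ``Approximating CSPs with global cardinality constraints using SDP hierarchies,'' in \emph{Proc. ACM--SIAM Symp. Discrete Algorithms}, 2012.

\bibitem{CK} I.~Csisz\'ar and J.~K\"orner, \emph{Information Theory: Coding Theorems for Discrete Memoryless Systems}, 2nd~ed. Cambridge University Press, 2011.

\end{thebibliography}

\end{document}
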